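\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\tG}{\tilde{\Gamma}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{claim}[theo]{Claim}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\begin{document}

\title[Ball quotients with cusps]{Ball quotients with cusps: Galois conjugates and
arithmeticity of the surfaces of minimal volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

A complex hyperbolic surface of finite volume is a quotient $X=\Gamma\backslash\BB$
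of the complex $2$-ball by a torsion free lattice $\Gamma\subset PU(2,1)$. If the
holomorphic sectional curvature is $-1$, its volume equals $\frac{8\pi^2}{3}e(X)$,
where $e(X)$ is the topological Euler number. Hirzebruch constructed in \cite{Hi} an
example with $e(X)=1$, so the minimal volume is $\frac{8\pi^2}{3}$ (cf. \cite{HP}).
The Euler number of a compact quotient is divisible by $3$, hence every surface of
minimal volume has cusps.

The group $PU(2,1)$ contains nonarithmetic lattices, both with and without cusps
(\cite{DM}, \cite{DPP}). It is nevertheless a folklore expectation that locally
symmetric spaces of minimal volume are arithmetic. In this article we prove it for
complex hyperbolic surfaces.

The arithmetic surfaces with $e(X)=1$ were studied by Stover in \cite{St}. Later Di
Cerbo and Stover (\cite{DS}) classified, without assuming arithmeticity, the surfaces
with $e(X)=1$ which admit a \emph{smooth} toroidal compactification. There are five of
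them, and all turn out to be arithmetic. Their hypothesis means that the parabolic
elements of $\Gamma$ have no rotational part, and this does not follow from the absence
of torsion. To our knowledge the question remained open for $e(X)=1$ in general, and for
$e(X)=2$ even in the presence of a smooth compactification.

Our approach does not go through a classification. We look instead at the Galois
conjugates of $\Gamma$, and we begin by determining their behaviour at infinity.

\begin{theo}\label{conj}
Let $X=\Gamma\backslash\BB$ be a noncompact complex hyperbolic surface of finite volume,
let $\tG$ be the inverse image of $\Gamma$ in $SU(2,1)$, and let $\sigma\in\Aut(\CC)$.
After composing $\sigma$ with complex conjugation if necessary, the following hold.

\noindent
i) The group $\sigma(\tG)$ preserves a ball $\BB'\subset\PP^2$, and there is a
holomorphic map $f:\BB\to\BB'$ with $f(\gamma x)=\sigma(\gamma)f(x)$ for all
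$\gamma\in\tG$.

\noindent
ii) The map $f$ is unramified near each cusp. Thus its ramification divisor descends to
a compact divisor $R\subset X$, possibly zero.
\end{theo}

From this we derive our main result.

\begin{theo}\label{main}
Let $X=\Gamma\backslash\BB$ be a noncompact complex hyperbolic surface of finite volume.
If $e(X)\le 7$, or if $e(X)\in\{9,11\}$, then $\Gamma$ is arithmetic.
\end{theo}

Since a nonuniform arithmetic lattice in $PU(2,1)$ is, up to conjugation, commensurable
with a Picard modular group, we obtain:

\begin{cor}
Every complex hyperbolic surface of minimal volume is arithmetic, and is commensurable
with a Picard modular surface. The same holds for the second smallest volume
$\frac{16\pi^2}{3}$.
\end{cor}

The idea of proving arithmeticity by studying the ramification of a map attached to a
Galois conjugate is due to Klingler (\cite{Kl}) and Yeung (\cite{Ye}). They used it for
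compact quotients of Picard number one, in particular for fake projective planes. For
the Deligne--Mostow lattices the maps $f$ are the components of the modular embeddings
of Cohen and Wolfart (\cite{CW}), and the characteristic numbers which we attach to $f$
were introduced, as commensurability invariants, by McMullen (\cite{Mc}) and by Kappes
and M\"oller (\cite{KM}). We also rely on the integrality of complex hyperbolic
lattices, deduced in \cite{BU} and \cite{BFMS} from a theorem of Esnault and Groechenig
(\cite{EG}).

In our situation nothing is known about the Picard number, and three facts take the
place of that hypothesis. The curve $R$ is compact (section \ref{cusps}); if it is not
zero, its self-intersection is positive (section \ref{ram}); and the pull back under $f$
of the canonical class is congruent modulo $3$, up to sign, to the logarithmic canonical
class (section \ref{euler}). For small $e(X)$ these conditions are incompatible.

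\section{Cusps and toroidal compactifications}\label{prelim}

We collect here some classical material and fix the notation used in the rest of the
paper. We take as model for the ball
$$
\BB=\{(w:z:1)\in\PP^2 \mid \im w>|z|^2\},
$$
and view $SU(2,1)$ as its stabilizer in $SL(3,\CC)$. Let $\Gamma$ and $\tG$ be as in
theorem \ref{conj}. The kernel of $\tG\to\Gamma$ is the group $\mu_3$ of scalar
matrices.

When we consider a cusp, we conjugate $\tG$ so that the cusp is the point $(1:0:0)$. The
unipotent elements of its stabilizer in $\tG$ have the form
\begin{equation}\label{unip}
\gamma=\begin{pmatrix}1&2i\bar\lambda&\mu\\0&1&\lambda\\0&0&1\end{pmatrix},
\qquad \im\mu=|\lambda|^2 .
\end{equation}
They form a lattice in the Heisenberg group, so the numbers $\lambda$ which occur form a
lattice in $\CC$. An arbitrary element of the stabilizer is upper triangular with
diagonal $(\alpha,\alpha^{-2},\alpha)$, where $|\alpha|=1$. It acts on the coordinate
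$z$ with linear part $\alpha^{-3}$. As this rotation preserves a lattice, its order is
$1,2,3,4$ or $6$, whence
\begin{equation}\label{36}
\alpha^{36}=1 .
\end{equation}

Choose a neat normal subgroup $\Gamma_0\subset\tG$ of finite index. Then
$\Gamma_0\cap\mu_3=1$, and the cusp stabilizers in $\Gamma_0$ are unipotent. Set
$$
X_0:=\Gamma_0\backslash\BB,\qquad G:=\tG/\Gamma_0,
$$
and let $d$ be the degree of the \'etale covering $X_0\to X$.

For a given cusp, let $\Lambda\subset\CC$ be the lattice of those $\lambda$ which come
from elements of $\Gamma_0$, and let $w\mapsto w+c$, with $c>0$, generate the group of
elements of $\Gamma_0$ of the form (\ref{unip}) with $\lambda=0$. The toroidal
compactification $Y=X_0\cup D$ is a smooth projective surface on which $G$ acts (see
\cite{Mok}, where arithmeticity is not assumed). The component of $D$ at our cusp is
the elliptic curve $\CC/\Lambda$. Near it we have local coordinates $z$ and
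$$
q:=\exp(2\pi i w/c),
$$
and $D=\{q=0\}$.

The tautological bundle $\hol_{\PP^2}(-1)$ descends to $X_0$. Near the cusp it has the
frame $s:=(w,z,1)$, which is invariant under the matrices (\ref{unip}). We use these
frames to extend it to a $G$-linearized line bundle $H$ on $Y$. An element of $\tG$
fixing the cusp satisfies
\begin{equation}\label{frame}
\gamma\, s(x)=\alpha\, s(\gamma x).
\end{equation}

Under the $SL(3,\CC)$-equivariant isomorphism $\hol_{\PP^2}(-3)\cong K_{\PP^2}$ the
frame $s^3$ corresponds to $dw\wedge dz=\frac{c}{2\pi i}\frac{dq}{q}\wedge dz$.
Therefore, writing line bundles additively,
$$
L:=3H=K_Y+D .
$$

\begin{defin}
For line bundles $A,B$ on $Y$ we denote by $A\cdot B$ their intersection number on $Y$
divided by $d$.
\end{defin}

For the inverse images of compact curves in $X$ this is the usual intersection number
on $X$. The proportionality theorem (\cite{Mu}) says that $K_Y+D$ has self-intersection
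$3e(X_0)$ on $Y$, that is,
\begin{equation}\label{propor}
L^2=3e(X).
\end{equation}

\begin{rema}\label{stab}
Since $\Gamma$ is torsion free, the stabilizer in $G$ of a point of $X_0$ is $\mu_3$. An
element of $G$ which fixes a point of $D$ is represented by an element of $\tG$ fixing
the corresponding cusp.
\end{rema}

\begin{lemma}\label{integral}
Let $M$ be a $G$-linearized line bundle on $Y$ such that the stabilizer of each point
acts trivially on the fibre of $M$ over that point. Then $M^2$ and $M\cdot L$ are
integers.
\end{lemma}

\begin{proof}
The quotient $\bar X:=Y/G$ is a normal projective surface, and $Y\to\bar X$ has degree
$d$. By hypothesis $M$ is the pull back of a line bundle $\bar M$ on $\bar X$, so
$M^2=\bar M^2\in\ZZ$.

The group $\mu_3$ acts trivially on $L$. By (\ref{frame}), an element fixing a point of
$D$ acts on the fibre of $L$ by $\alpha^3$. If $\alpha^3\ne1$, this element has only
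finitely many fixed points on $\CC/\Lambda$. Hence $L$ descends to a line bundle on the
complement of a finite set $\Sigma\subset\bar X$. Write $\bar M=\hol(C_1-C_2)$, where
$C_1,C_2$ are very ample curves not meeting $\Sigma$. Then $M\cdot L$ is the difference
of the degrees of this line bundle on $C_1$ and on $C_2$.
\end{proof}

\section{Galois conjugates are unramified at the cusps}\label{cusps}

This section is devoted to the proof of theorem \ref{conj}.

For $\sigma\in\Aut(\CC)$ let $V^\sigma$ be the local system on $X_0$ given by
$\gamma\mapsto\sigma(\gamma)$, where $\sigma$ is applied to the matrix entries. It is
irreducible by Borel's density theorem, and its isomorphism class does not change if we
conjugate $\tG$.

Recall that a polarized complex variation of Hodge structure on $V^\sigma$ is given by
an invariant Hermitian form $h$ and an equivariant $h$-orthogonal decomposition
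$\CC^3=\bigoplus_p V^p(x)$, $x\in\BB$, with $(-1)^ph$ positive definite on $V^p$. One
requires that the subspaces $F^p:=\bigoplus_{r\ge p}V^r$ vary holomorphically, and that
derivatives of sections of $F^p$ lie in $F^{p-1}$ (transversality). We shall use the
following known results.

\begin{theo}\label{known}
a) For every $\sigma$ the local system $V^\sigma$ carries a polarized complex variation
of Hodge structure. The filtration is unique up to a shift of the indices.

\noindent
b) The numbers $\tr\Ad\gamma$, $\gamma\in\Gamma_0$, are algebraic integers. If they are
all rational, then $\Gamma$ is arithmetic.
\end{theo}

Existence in a) follows from the local rigidity of $\Gamma_0$ (\cite{GR}) by the
theorems of Simpson and Mochizuki (\cite{Si}, \cite{Mo}); see \cite{BU}. Uniqueness is
\cite[1.13]{De}. The first assertion of b) is proved in \cite{BU} and \cite{BFMS}, and
the second then follows from the usual arithmeticity criterion (\cite[\S12]{DM}).

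\begin{proof}[Proof of theorem \ref{conj}]
By uniqueness, and since $\Gamma_0$ is normal, the filtration $F$ is equivariant under
the whole group $\tG$. The form $h$ is unique up to a real factor and
$\det\sigma(\gamma)=1$, so $h$ too is invariant under $\sigma(\tG)$.

The indices $p$ with $V^p\neq0$ are consecutive, because a gap would give a flat
subbundle. We let the smallest one be $0$, and we call \emph{type} of $\sigma$ the list
of the dimensions of the $V^p$, in decreasing order of $p$. The type $(3)$ does not
occur, since a nontrivial unipotent matrix preserves no definite form. There remain the
types
$$
(1,2),\qquad(2,1),\qquad(1,1,1).
$$
Composing $\sigma$ with complex conjugation reverses the type.

Fix a cusp, and let $e_1,e_2,e_3$ be the standard basis of $\CC^3$. The monodromy of
$V^\sigma$ around $D$ is $\exp N$, where
$$
Ne_1=Ne_2=0,\qquad Ne_3=\sigma(c)\,e_1 .
$$
By Schmid's nilpotent orbit theorem (\cite[4.12]{Sch}), the flag
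$$
\Psi(z,q):=\exp\Bigl(-\frac wc N\Bigr)F(w,z)
$$
extends holomorphically across $q=0$. Set $F_\infty(z):=\Psi(z,0)$, for $z\in\CC$. By
continuity, the derivative with respect to $z$ of a section of $F^p_\infty$ lies in
$F^{p-1}_\infty$.

By \cite[6.16]{Sch}, $F_\infty(z)$ is the Hodge filtration of a mixed Hodge structure of
which $N$ is a morphism of type $(-1,-1)$. (One applies these theorems to the real
variation $V^\sigma\oplus\overline{V^\sigma}$.) Such a morphism is strict, i.e.,
$N(F^{p+1}_\infty)=F^p_\infty\cap N(\CC^3)$. In our case this reads
\begin{equation}\label{strict}
F^{p+1}_\infty(z)\not\subset\langle e_1,e_2\rangle\iff e_1\in F^p_\infty(z).
\end{equation}

Finally, if $\gamma\in\Gamma_0$ is as in (\ref{unip}), then $\sigma(\gamma)$ commutes
with $N$, and the equivariance of $F$ gives
\begin{equation}\label{equiv}
F_\infty(z+\lambda)=
\exp\Bigl(-\frac{2i\bar\lambda z+\mu}{c}\,N\Bigr)\,\sigma(\gamma)\,F_\infty(z).
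\end{equation}

\begin{claim}
The type $(1,1,1)$ does not occur.
\end{claim}

\noindent\emph{Proof of the claim.}
By (\ref{strict}), for each $z$ exactly one of the two closed conditions
$$
F^2_\infty(z)\subset\langle e_1,e_2\rangle,\qquad e_1\in F^1_\infty(z)
$$
holds. Since $\CC$ is connected, it is the same one for all $z$.

In the first case $e_1\notin F^1_\infty(z)$, so the line $F_\infty^2(z)$ is spanned by a
vector $(\varphi(z),1,0)$, with $\varphi$ entire. Transversality gives
$\varphi'(z)e_1\in F^1_\infty(z)$, hence $\varphi$ is constant. But (\ref{equiv}) gives
$\varphi(z+\lambda)=\varphi(z)+\sigma(2i\bar\lambda)$ for all $\lambda\in\Lambda$, a
contradiction.

In the second case $F^2_\infty(z)$ is spanned by a vector $(\psi(z),\varphi(z),1)$, and
$F^1_\infty=F^2_\infty\oplus\CC e_1$. Transversality gives
$(\psi',\varphi',0)\in F^1_\infty$, so $\varphi$ is again constant. But (\ref{equiv})
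gives $\varphi(z+\lambda)=\varphi(z)+\sigma(\lambda)$, a contradiction. The claim is
proved.

\medskip
We may therefore assume that $\sigma$ has type $(1,2)$. The $h$-negative lines form a
ball $\BB'\subset\PP^2$, and $f(x):=F^1(x)$ is the map required in i).

By (\ref{strict}) with $p=0$, the line $F^1_\infty(z)$ is never contained in
$\langle e_1,e_2\rangle$. Hence, in a neighbourhood of $\{q=0\}$, the line $\Psi^1(z,q)$
is spanned by a holomorphic vector $(\psi,\varphi,1)$, and $f(w,z)$ is spanned by
\begin{equation}\label{sprime}
s':=\Bigl(\frac{\sigma(c)}{c}\,w+\psi(z,q),\ \varphi(z,q),\ 1\Bigr).
\end{equation}
By (\ref{equiv}) we have $\varphi(z+\lambda,0)=\varphi(z,0)+\sigma(\lambda)$ for
$\lambda\in\Lambda$. The entire function $\partial_z\varphi(z,0)$ is thus doubly
periodic, hence equal to a constant $\kappa$, and
\begin{equation}\label{kappa}
\sigma(\lambda)=\kappa\lambda\qquad\text{for all }\lambda\in\Lambda .
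\end{equation}
In particular $\kappa\ne0$.

Let $J$ be the Jacobian determinant, with respect to $(w,z)$, of the first two
components of $s'$. On functions of $(z,q)$ we have
$\partial_w=\frac{2\pi i}{c}\,q\,\partial_q$. Therefore $J$ is a holomorphic function of
$(z,q)$, and
\begin{equation}\label{jac}
J(z,0)=\frac{\sigma(c)}{c}\,\kappa\neq0 .
\end{equation}
So the ramification locus of $f$ in $X_0$ does not accumulate at any point of $D$. This
proves ii).
\end{proof}

\begin{rema}
Let $\tau$ be the ratio of two generators of $\Lambda$. By (\ref{kappa}),
$\sigma(\tau)=\tau$ if $\sigma$ has type $(1,2)$, and hence $\sigma(\tau)=\bar\tau$ if
$\sigma$ has type $(2,1)$. Thus $\QQ(\tau)$ is an imaginary quadratic field, the same
for all the cusps, whether or not $\Gamma$ is arithmetic.
\end{rema}

\section{The ramification curve}\label{ram}

We keep an automorphism $\sigma$ of type $(1,2)$, and we study the intersection numbers
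of the divisor $R$.

The group $\tG$ acts through $\sigma$ on $f^*\hol_{\PP^2}(-1)$. This bundle descends to
$X_0$, and the frames $s'$ of (\ref{sprime}) extend it to a $G$-linearized line bundle
$H'$ on $Y$. By construction $H'$ is the canonical extension of the Hodge bundle $F^1$.
Comparing last coordinates, we see that an element of $\tG$ fixing the cusp satisfies
\begin{equation}\label{frame2}
\sigma(\gamma)\,s'(x)=\sigma(\alpha)\,s'(\gamma x).
\end{equation}

Set $L':=3H'$. Pulling back $2$-forms by $f$ gives a homomorphism $L'\to L$ over $X_0$,
which in the frames $s'^3$ and $s^3$ is multiplication by $J$. By (\ref{jac}) it extends
to an isomorphism along $D$. Denoting again by $R$ the inverse image of $R$ in $Y$, we
have therefore
\begin{equation}\label{hurwitz}
L=L'+R .
\end{equation}

The Hermitian forms defining $\BB$ and $\BB'$ induce metrics on $L$ and $L'$ over $X_0$.
Their Chern forms $\omega$ and $\omega'$ descend to $X$. Here $\omega$ is an invariant
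K\"ahler form of $\BB$, and $\omega'$ is the pull back under $f$ of the corresponding
form of $\BB'$. For a variation with unipotent local monodromy, the Chern numbers of the
canonically extended Hodge bundles are the integrals of the Chern forms of the Hodge
metrics (\cite[\S5]{CKS}, \cite[\S5]{Ko}). Hence
\begin{equation}\label{volumes}
L^2=\int_X\omega^2,\qquad L'^2=\int_X\omega'^2 .
\end{equation}

We need the Schwarz lemma together with its equality case. By a \emph{complex geodesic}
we mean a nonempty intersection of $\BB$ with a projective line, and we call it
\emph{special} if $\omega-\omega'$ restricts to zero on it.

\begin{lemma}\label{schwarz}
1) We have $0\le\omega'\le\omega$.

\noindent
2) If $\omega-\omega'$ vanishes on a complex tangent line at a point of $\BB$, then the
complex geodesic with this tangent line is special.

\noindent
3) If two distinct special geodesics meet in $\BB$, then $f$ is the restriction of a
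projective transformation.
\end{lemma}

\begin{proof}
Identify $\BB$ and $\BB'$ projectively with the unit ball of $\CC^2$, so that the point
under consideration and its image are the origin. For unit vectors $u,v$, the function
$\zeta\mapsto\langle f(\zeta v),u\rangle$ maps the unit disc to itself and fixes $0$.
Hence $\|df_0\|\le1$, which gives 1).

If $u:=df_0(v)$ is a unit vector, this function is the identity. The component of
$f(\zeta v)$ orthogonal to $u$ then has squared norm at most $1-|\zeta|^2$, so it
vanishes by the maximum principle. Thus $f(\zeta v)=\zeta\,df_0(v)$, which gives 2).

In the situation of 3) the semipositive form $\omega-\omega'$ has two independent null
directions at the origin, so it vanishes there. The previous formula then holds for all
$v$, and $f$ is linear.
\end{proof}

\begin{prop}\label{positive}
Assume that $f$ is not the restriction of a projective transformation. Then $L'^2>0$ and
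$R^2>0$. Moreover $L'\cdot R$ is a positive even integer, and
$(L'\cdot R)^2\ge L'^2\,R^2$.
\end{prop}

\begin{proof}
Since $f$ is unramified near the cusps, (\ref{volumes}) shows that $L'^2>0$.

If $R=0$, then (\ref{hurwitz}) and (\ref{volumes}) give
$\int_X\omega'^2=\int_X\omega^2$. As $0\le\omega'\le\omega$, this forces
$\omega'=\omega$, contrary to 3) of lemma \ref{schwarz}. So $R\neq0$.

Since $R$ is compact, we have
$$
R^2=(L-L')\cdot R=\int_R(\omega-\omega')\ge0 .
$$
Suppose that $R^2=0$, and let $C$ be an irreducible component of the inverse image of
$R$ in $\BB$. Then $\omega-\omega'$ restricts to zero on $C$. By lemma \ref{schwarz},
the complex geodesics tangent to $C$ at its smooth points are special, and distinct
special geodesics are disjoint.

If $C$ were not contained in a line, it would have a smooth point $x$ which is not a
flex. For $y\in C\setminus\{x\}$ close to $x$, the tangent lines at $x$ and at $y$ would
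be distinct and would meet close to $x$, hence inside $\BB$. This is impossible.
Therefore all the components $C$ are special geodesics, and they are pairwise disjoint.

It follows that $R=\sum r_iC_i$, where the $C_i\subset X$ are disjoint smooth compact
totally geodesic curves. The normal bundle of a line in $\PP^2$ is $\hol(1)$, so
$C_i^2=-\frac13\int_{C_i}\omega<0$. Thus $R^2=\sum r_i^2C_i^2<0$, a contradiction. We
have shown that $R^2>0$.

The Hodge index theorem on $Y$ now gives $(L'\cdot R)^2\ge L'^2R^2>0$, and
$L'\cdot R=\int_R\omega'\geq 0$. Finally $R$ does not meet the boundary, so
$$
L'\cdot R=K_X\cdot R-R^2 ,
$$
and this is an even integer by the adjunction formula on a smooth compactification
of $X$.
\end{proof}

\section{The Euler number of a nonarithmetic surface}\label{euler}

We can now conclude. The missing ingredient is a congruence, which comes from the action
of $\sigma$ on the roots of unity.

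\begin{prop}\label{congruence}
Let $\sigma$ have type $(1,2)$. There are a sign $\epsilon=\pm1$ and a line bundle $P$
on $Y$ such that
$$
L'=\epsilon L+3P,\qquad P^2\in\ZZ,\qquad P\cdot L\in\ZZ .
$$
\end{prop}

\begin{proof}
Choose an integer $t$, necessarily prime to $6$, such that $\sigma(\zeta)=\zeta^t$ for
all $36$-th roots of unity $\zeta$. Consider the $G$-linearized line bundle
$$
M:=H'-tH .
$$
A scalar $\zeta\in\mu_3$ acts on $H$ by $\zeta$ and on $H'$ by $\sigma(\zeta)$, hence
trivially on $M$. By (\ref{frame}) and (\ref{frame2}), an element fixing a point of $D$
acts on the fibre of $M$ by $\sigma(\alpha)\alpha^{-t}$, which equals $1$ by (\ref{36}).
In view of remark \ref{stab}, lemma \ref{integral} applies, and $M^2$ and $M\cdot L$ are
integers.

Write $t=\epsilon+3k$ with $\epsilon=\pm1$ and $k\in\ZZ$, and set $P:=M+kL$. Then
$3P=L'-\epsilon L$. Since $L^2=3e(X)$ is an integer, so are $P^2$ and $P\cdot L$.
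\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Assume that $\Gamma$ is not arithmetic and that $e:=e(X)\le11$. We must show that $e=8$
or $e=10$.

By b) of theorem \ref{known} there are $\gamma\in\Gamma_0$ and $\sigma\in\Aut(\CC)$ with
$$
\sigma(\tr\Ad\gamma)\ne\tr\Ad\gamma .
$$
This trace is real, so the inequality persists if we compose $\sigma$ with complex
conjugation. We may thus assume that $\sigma$ has type $(1,2)$. If $f$ were the
restriction of a projective transformation, then $\gamma$ and $\sigma(\gamma)$ would be
conjugate in $PGL(3,\CC)$ and would have the same adjoint trace. Hence proposition
\ref{positive} applies.

By (\ref{propor}) and proposition \ref{congruence}, the numbers
$$
L^2=3e,\quad L\cdot L'=3\epsilon e+3\,P\cdot L,\quad
L'^2=3e+6\epsilon\,P\cdot L+9P^2
$$
are multiples of $3$. Since $R=L-L'$, so are $L'\cdot R$ and $R^2$. By proposition
\ref{positive} we can write
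$$
L'^2=3a,\qquad L'\cdot R=6b,\qquad R^2=3m,
$$
with \emph{positive} integers $a,b,m$. Expanding $L^2=(L'+R)^2$, and using the
inequality of the same proposition, we get
\begin{equation}\label{numer}
e=a+4b+m,\qquad am\le4b^2 .
\end{equation}
In particular $b\le2$. We distinguish two cases.

\smallskip
i) $\epsilon=1$. Then $R=-3P$, so $m=3P^2$ is divisible by $3$. If $b=2$ we get
$e\ge1+8+3=12$, which is excluded. Hence $b=1$ and $am\le4$, so $a=1$, $m=3$ and $e=8$.

\smallskip
ii) $\epsilon=-1$. Then $3P=L+L'=2L'+R$, whence $9P^2=12a+24b+3m$. Dividing by $3$ and
reducing modulo $3$, we find
$$
a+m\equiv b \pmod 3 .
$$
If $b=1$, then $am\le4$ gives $2\le a+m\le5$, so $a+m=4$ and $e=8$. If $b=2$, then
$a+m=e-8\le3$, so $a+m=2$ and $e=10$.
\end{proof}

\begin{rema}
We do not know whether a nonarithmetic surface with $e=8$ or $e=10$ exists, and we do
not claim that the bound $e\geq 8$ is sharp. The proof shows that, for every $\sigma$ of
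type $(1,2)$ which moves some adjoint trace, the triple $(L'^2,\,L'\cdot R,\,R^2)$ would
have to be one of
$$
(3,6,9),\qquad(6,6,6),\qquad(9,6,3)
$$
if $e=8$, and $(3,12,3)$ if $e=10$.
\end{rema}

\end{document}
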